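\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{deft}{Definition}
\theoremstyle{remark}
\newtheorem*{notat}{\textbf{Notations}}
\newtheorem*{rques}{\textbf{Remarks}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\title{The three-dimensional guiding center approximation\\ for Coulomb point charges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ identical point charges in $\R^3$, interacting through the exact Coulomb force in the mean-field scaling, in a uniform magnetic field of strength at least $N^{1/2+a}$, $a>0$. We prove that on every bounded time interval their empirical measure converges to the solution of the guiding center Vlasov-Poisson system. There is no cut-off and no noise, and the limiting initial datum is any bounded density with compact support. The result is deterministic, and for this statement the exponent $1/2$ is sharp. It applies to almost every sequence of independent initial data, for which we also obtain the parallel motion, the gyration and the electric drift of individual particles.
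\end{abstract}

\section{Introduction and main results}

\subsection{Physical motivation}

The kinetic description of a strongly magnetized plasma rests on two approximations. The particles are first replaced by a continuous density solving the Vlasov-Poisson system, and the fast rotation around the field lines is then averaged out. The second step has been justified in many regimes. For point charges in three dimensions, the first one is a long-standing open problem. The purpose of this paper is to show that, when the field is strong enough, both steps can be performed together, starting from Newton's equations.

\subsubsection{Heuristic study}

Choose units in which the size of the plasma, the thermal speed and the plasma frequency are of order one. Two of the $N$ particles passing at distance $b$ exchange a velocity of order $1/(Nb)$, so that a hard collision requires $b\lesssim1/N$. In a unit of time, a given particle passes within distance $b$ of about $Nb^2$ others. Its closest encounter therefore has $b\sim N^{-1/2}$, which is harmless. However, $N^{-1/2}$ is also the statistical error with which the mean field predicts the positions. A comparison with the mean-field trajectories thus cannot exclude that \emph{every} particle has a hard collision.

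In a magnetic field of strength $1/\epsilon$, a particle follows a helix of radius $r_L\sim\epsilon$. If $\epsilon\ll N^{-1/2}$, most of these helices lie on disjoint cylinders and most impact parameters are known in advance. The force between neighbouring particles is still of order one, and their parallel motion is not known in advance. But two identical particles moving along parallel lines can only keep or exchange their velocities, and neither outcome changes the distribution function. This effect is familiar to physicists (\cite{EF}, \cite{DO}) and will be central in the proof.

\subsubsection{The mathematical model}

We study the system
\begin{equation}\label{newton}
\left\{\begin{array}{l}
\dot x_i=v_i,\qquad \dot v_i=\dfrac{v_i\wedge e_z}{\epsilon}+F_i,\qquad 1\le i\le N,\\[2mm]
F_i=\dfrac1N\displaystyle\sum_{j\ne i}K(x_i-x_j),\qquad K(x)=\dfrac{x}{4\pi|x|^3},
\end{array}\right.
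\end{equation}
with $x_i,v_i\in\R^3$ and $\epsilon=\epsilon_N$. By conservation of energy, solutions issued from distinct positions are global. We write $x=(x_\perp,z)$ and $v=(v_\perp,u)$, and we define the empirical measure on $\R^3\times\R$:
$$\mu_N(t)=\frac1N\sum_{i=1}^N\delta_{(x_i(t),u_i(t))}.$$

\subsubsection{The guiding center approximation}

The expected limit is the guiding center Vlasov-Poisson system for $f(t,x,u)$:
\begin{equation}\label{gc}
\left\{\begin{array}{l}
\partial_tf+u\,\partial_zf+E_\parallel\,\partial_uf=0,\\
E=K*\rho,\qquad \rho=\int f\,du,\\
f_{|t=0}=f_0.
\end{array}\right.
\end{equation}
Here $E_\parallel=E\cdot e_z$. The transport takes place along the field lines, which are coupled through the three-dimensional Poisson equation.

\subsection{Existing results}

\begin{enumerate}
\item \underline{Starting from the Vlasov-Poisson system}. System (\ref{gc}) was derived by Fr\'enod and Sonnendr\"ucker (\cite{FS1}) and by Golse and Saint-Raymond (\cite{GSR}). The finite Larmor radius regime, in which perpendicular lengths are measured in units of $r_L$ so that the electric drift becomes visible, was introduced in \cite{FS2}. Han-Kwan (\cite{HK}) treated it in three dimensions with a self-consistent field. His paper, in which the parallel and perpendicular variables are handled by different mechanisms, is the starting point of this work. All these results take the Vlasov equation for granted.

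\item \underline{From particles to kinetic equations}. The mean-field limit is classical for Lipschitz forces (\cite{BH}, \cite{Do}). It was proved by Hauray and Jabin (\cite{HJ}) for singularities $|x|^{-\alpha}$ with $\alpha<1$, and by Bresch, Duerinckx and Jabin (\cite{BDJ}) for locally square integrable forces, that is $\alpha<3/2$. The Coulomb force has $\alpha=2$. It has been treated with a cut-off at distance $N^{-\delta}$, for $\delta<1/3$ by Lazarovici and Pickl (\cite{LP}) and for $\delta<5/12$ by Feistl-Held and Pickl (\cite{FP}). In dimension one the force is bounded, and Hauray (\cite{Ha}) obtained the limit from a weak-strong stability estimate.

\item \underline{From particles to fluid equations}. For the exact Coulomb force, the modulated energy method gives the limit for monokinetic data (Duerinckx and Serfaty, appendix of \cite{Se}). In the plane and with a magnetic field, it leads to incompressible Euler equations (\cite{HKI}, \cite{BCY}).
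\end{enumerate}
To our knowledge, no nonlinear Vlasov equation with general initial data has so far been derived from the deterministic dynamics of three-dimensional Coulomb point charges.

\subsection{Some useful definitions}

\begin{notat}
For a finite signed measure $\nu$ on $\R^d$, we denote by $\|\nu\|$ the supremum of $\int\varphi\,d\nu$ over the $1$-Lipschitz functions with $|\varphi|\le1$. The initial field line of particle $i$ is $X_i=x_{i,\perp}(0)\in\R^2$. We write $X_{ij}=X_i-X_j$, and likewise $z_{ij}$, $u_{ij}$. The integer $N$ is always large enough. The constants $C$ and the quantities $o(1)$ may depend on the time $T$, on the assumptions on the data and on fixed exponents.
\end{notat}

In all the paper, $f_0$ is a bounded probability density on $\R^3\times\R$ with compact support. By a solution of (\ref{gc}) we mean a nonnegative weak solution, weakly continuous in time, which is bounded and compactly supported on each interval $[0,T]$. Such a solution exists (Proposition \ref{exist}).

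\begin{deft}
A sequence of initial configurations, indexed by $N$, is \emph{admissible} for $f_0$ if each of the following properties holds for $N$ large.
\begin{itemize}
\item[(A1)] $|x_i(0)|+|v_i(0)|\le C$, and $|x_i(0)-x_j(0)|\ge1/N$ for $i\ne j$.
\item[(A2)] For each fixed $\eta\in(0,1/4]$, no disc of radius $N^{-1/2-\eta}$ contains more than $m_\eta$ of the points $X_i$, where $m_\eta$ does not depend on $N$. Moreover, at most $N^{1-\eta}$ of these points have another one within distance $N^{-1/2-\eta}$.
\item[(A3)] $\|\mu_N(0)-f_0\|\le N^{-\beta}$ for some fixed $\beta>0$.
\end{itemize}
\end{deft}

\subsection{Statement of the results}

\begin{thm}\label{main}
Assume that $\epsilon_N\le N^{-1/2-a}$ for some $a\in(0,1]$. Let $f$ be a solution of (\ref{gc}). Then for every admissible sequence and every $T>0$, we have for $N$ large:
\begin{equation}
\sup_{0\le t\le T}\|\mu_N(t)-f(t)\|\le N^{-\min(a,\beta)/300}.
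\end{equation}
\end{thm}

Independent data are admissible, and for them we can follow each particle. Let $R(\tau)$ be the rotation defined by $\frac{d}{d\tau}R(\tau)v=R(\tau)v\wedge e_z$, $R(0)=\mathrm{Id}$. The guiding center of particle $i$ is
$$\xi_i=x_{i,\perp}+\epsilon\,v_i\wedge e_z.$$

\begin{thm}\label{random}
Assume that $\epsilon_N\le N^{-1/2-a}$ for some $a\in(0,1]$. Let $(x_i(0),v_i(0))_{i\ge1}$ be independent, with a common bounded and compactly supported density $G_0$ on $\R^6$, and let $f_0=\int G_0\,dv_\perp$. Then the first $N$ terms almost surely form an admissible sequence, with $\beta=1/7$.

Moreover, let $\bar x=(X_1,\bar z)$ and $\bar u$ solve $\dot{\bar z}=\bar u$, $\dot{\bar u}=E_\parallel(t,\bar x)$ with initial data $(z_1(0),u_1(0))$. For every $T>0$,
\begin{equation}\label{force}
\int_0^T|F_1(t)-E(t,\bar x(t))|\,dt\to0\quad\text{in probability},
\end{equation}
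and the following convergences hold in probability, uniformly on $[0,T]$:
\begin{align}
(z_1(t),u_1(t))&\to(\bar z(t),\bar u(t)),\label{par}\\
R(-t/\epsilon)\,v_{1,\perp}(t)&\to v_{1,\perp}(0),\label{gyr}\\
\frac{\xi_1(t)-\xi_1(0)}{\epsilon}&\to\int_0^tE(s,\bar x(s))\wedge e_z\,ds.\label{drift}
\end{align}
\end{thm}

Finally, the assumption on the field in Theorem \ref{main} cannot be weakened.

\begin{thm}\label{sharp}
Assume that $\liminf\frac{\log(1/\epsilon_N)}{\log N}\le\frac12$, and let $f_0$ be the indicator function of $[0,1]^4$. There exists an admissible sequence such that, for every $T>0$,
$$\limsup_{N\to\infty}\ \sup_{0\le t\le T}\|\mu_N(t)-f(t)\|>0.$$
\end{thm}

The proof of Theorem \ref{main} has three ingredients. We first show that every particle stays close to its field line, whatever collisions occur, by applying O'Neil's angular momentum argument (\cite{ON}) to microscopic clusters. We then write the Coulomb force as a superposition of one-dimensional interactions inside flux tubes of all radii. Wide tubes are handled by an estimate in the spirit of \cite{Ha}. In thin tubes we symmetrize the weak formulation, as in the work of Delort and Schochet on vortex sheets (\cite{De}, \cite{Sc}), and we gain a power of the radius by integrating in time. The errors made in passing from one radius to another are absorbed by estimating all radii at once.

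\begin{rques}
\begin{enumerate}
\item No smallness, smoothness or stability condition is imposed on $f_0$. Since admissible sequences exist, Theorem \ref{main} also shows that the solution of (\ref{gc}) is unique.
\item The magnetic field does not keep all the particles apart. For independent data, of the order of $N^2\epsilon^2$ pairs have overlapping Larmor discs, and this number may be almost as large as $N$.
\item By exchangeability, (\ref{par}) and (\ref{gyr}) give the propagation of chaos in the full phase space, once the rotation is filtered out. Formula (\ref{drift}) identifies the electric drift on the scale of the Larmor radius.
\end{enumerate}
\end{rques}

\section{A priori uniform estimates}

\subsection{The Coulomb kernel and the limit system}

The classical heat kernel representation of the Coulomb potential gives
\begin{equation}\label{dec}
K=\int_0^\infty K_r\,\frac{dr}r,\qquad K_r(x)=(2\pi)^{-3/2}\,\frac{x}{r^3}\,e^{-|x|^2/2r^2}.
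\end{equation}
If $\rho$ is a bounded probability density, then $|\nabla^jK_r*\rho|\le Cr^{-j}\min(r\|\rho\|_\infty,r^{-2})$. Hence for $\ell\le1/2$ the field $E^\ell=\int_\ell^\infty K_r*\rho\,\frac{dr}{r}$ satisfies
\begin{equation}\label{El}
|E-E^\ell|\le C\ell,\qquad|\nabla E^\ell|\le C\log(1/\ell),\qquad|\nabla^2E^\ell|\le C/\ell,
\end{equation}
with $C$ depending only on $\|\rho\|_\infty$. In particular $E$ and the fields $E^\ell$ are uniformly bounded and log-Lipschitz.

\begin{prop}\label{exist}
System (\ref{gc}) has a global solution.
\end{prop}

\begin{proof}
Replace $E$ by $E^\ell$ in (\ref{gc}). The kernel is then bounded and Lipschitz, and there is a global solution transported by a measure-preserving flow (\cite{Do}). The function $n(x_\perp)=\int\rho\,dz$ does not depend on time, and $|K_r*\rho|\le C\|n\|_\infty$. Let $P(t)$ be the supremum of $|u|$ on the support up to time $t$. Since $\|\rho\|_\infty\le CP$, we get
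$$|E^\ell|\le C\int_0^\infty\min(rP,1,r^{-2})\frac{dr}r\le C\log(2+P).$$
Thus $P$ and $\rho$ are bounded on $[0,T]$, uniformly in $\ell$. By the log-Lipschitz bound, the flows and their inverses are equicontinuous. Any limit point transports $f_0$ to a solution of (\ref{gc}).
\end{proof}

\subsection{Confinement near the field lines}

Until the end of Section 3, the data are admissible and $\epsilon\le N^{-1/2-a}$.

\begin{lem}\label{count}
Let $\eta\in(0,1/4]$ and $g=N^{-1/2-\eta}$.
\begin{enumerate}
\item For every $i$, $\ \frac1N\sum_{j:\,|X_{ij}|\ge g}|X_{ij}|^{-2}\le CN^{2\eta}\log N$.
\item Join $i$ and $j$ when $|X_{ij}|\le g$. The connected components of this graph, called $g$-components, have at most $m_{\eta/2}$ elements.
\end{enumerate}
\end{lem}

\begin{proof}
By (A2), a disc of radius $s\ge g$ contains at most $C(s/g)^2$ points. Summing over the $O(\log N)$ relevant dyadic annuli gives the first claim. A connected set of $m_{\eta/2}+1$ points would lie in a disc of radius $m_{\eta/2}\,g\le N^{-1/2-\eta/2}$, which (A2) forbids.
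\end{proof}

\begin{prop}\label{conf}
For all $i$ and all $t\le T$, $\ |x_{i,\perp}(t)-X_i|\le N^{-1/2-a/8}$.
\end{prop}

\begin{proof}
\emph{Construction of clusters.} Set $r_-=N^{-1/2-a/4}$ and $r_+=N^{-1/2-a/8}$. The $r_+$-components have at most $m$ elements, with $m$ independent of $N$. Let $\Lambda=(r_+/r_-)^{1/m^2}$, which tends to infinity. A component has fewer than $m^2$ mutual distances $|X_{ij}|$. We can therefore attach to it a number $r\in\{r_-\Lambda^l:0\le l<m^2\}$ such that none of these distances lies in $(r,\Lambda r]$.

Since $\Lambda\ge2$, the relation $|X_{ij}|\le r$ is an equivalence relation on the component. We call its classes clusters, and we denote by $r_i$ the number attached to the component of $i$. If $i$ and $j$ are in different clusters, then
$$|X_{ij}|>\Lambda\max(r_i,r_j).$$
Let $[0,T^*]\subset[0,T]$ be the largest interval on which $|x_{i,\perp}-X_i|\le\Lambda r_i/4$ for all $i$. On this interval, $|x_i-x_j|\ge|X_{ij}|/2$ for particles in different clusters. By Lemma \ref{count}, the force $F_i^{\rm ext}$ exerted on $i$ by the other clusters satisfies
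$$|F_i^{\rm ext}|\le CQ,\qquad Q=N^{a/2}\log N.$$
Note that $\epsilon Q\le r_-$.

\emph{Energy of a cluster.} Fix a cluster $I$, with attached number $r$, and let
$$H=\frac12\sum_{i\in I}|v_i|^2+\frac1N\sum_{i,j\in I,\ i<j}\frac1{4\pi|x_i-x_j|}.$$
We have $H(0)\le C$ by (A1), and $\dot H=\sum_Iv_i\cdot F_i^{\rm ext}\le CQ\sqrt H$. Hence $|v_i|\le CQ$, and $\epsilon|v_i|\le Cr$.

\emph{Angular momentum of a cluster.} Take one of the points $X_i$, $i\in I$, as the origin of the perpendicular plane, and set
$$\Theta=\sum_{i\in I}\left(|\xi_i|^2-\epsilon^2|v_{i,\perp}|^2\right),\qquad d=\max_{t\le T^*}\max_{i\in I}|x_{i,\perp}(t)|.$$
From (\ref{newton}) we get
\begin{equation}\label{xi}
\dot\xi_i=\epsilon\,F_i\wedge e_z,
\end{equation}
so that $\dot\Theta=2\epsilon\sum_Ix_{i,\perp}\cdot(F_i\wedge e_z)$. The internal forces are central and cancel in this sum. Thus $|\dot\Theta|\le C\epsilon Qd\le Crd$. Since $|\Theta(0)|\le Cr^2$ and $\epsilon|v_i|\le Cr$, we obtain $d^2\le C(r^2+rd)$, that is $d\le Cr$.

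Consequently $|x_{i,\perp}-X_i|\le Cr_i<\Lambda r_i/4$ on $[0,T^*]$. It follows that $T^*=T$, and we conclude because $\Lambda r_i\le r_+$.
\end{proof}

\subsection{Reduction to a system on the field lines}

Let $y_i(t)=(X_i,z_i(t))$ be the projection of particle $i$ on its initial field line.

\begin{prop}\label{red}
Let $0<\eta\le a/32$. There is a set $\G$ of indices, independent of time, whose complement has at most $CN^{1-\eta}$ elements, and such that for $i\in\G$ and $t\le T$:
\begin{equation}\label{redeq}
|F_i|\le N^{3\eta},\qquad F_i=\frac1N\sum_{j\in\G\setminus\{i\}}K(y_i-y_j)+\mathcal E_i,\qquad\text{with}\quad\frac1N\sum_{i\in\G}|\mathcal E_i|\le N^{-\eta/3}.
\end{equation}
Moreover $|X_{ij}|>N^{-1/2-\eta}$ for $i\in\G$ and $j\ne i$.
\end{prop}

\begin{proof}
Let $g=N^{-1/2-\eta}$ and $g'=N^{-1/2-\eta/4}$. Discard every $g'$-component which contains two points at distance at most $g$, and call $\G$ the set of remaining indices. The bound on the complement follows from (A2) and Lemma \ref{count}, and the last claim holds by construction.

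For $i\in\G$ and $j\neq i$, Proposition \ref{conf} shows that $x_i-x_j$ and $y_i-y_j$ differ by at most $2N^{-3\eta}|X_{ij}|$. Therefore
$$|K(x_i-x_j)|\le C|X_{ij}|^{-2},\qquad|K(x_i-x_j)-K(y_i-y_j)|\le CN^{-3\eta}|X_{ij}|^{-2}.$$
By Lemma \ref{count}, $|F_i|\le CN^{2\eta}\log N$, and the replacement of $x$ by $y$ changes $F_i$ by at most $CN^{-\eta}\log N$. Finally, $|X_{ij}|>g'$ if $i\in\G$ and $j\notin\G$. The same lemma then gives
$$\frac1{N^2}\sum_{j\notin\G}\sum_{i\in\G}|X_{ij}|^{-2}\le CN^{-\eta}N^{\eta/2}\log N,$$
which bounds the contribution of the discarded particles.
\end{proof}

\section{Proof of Theorem \ref{main}}

We fix $\eta$ and $\G$ as in Proposition \ref{red}, and we set
$$\mu(t)=\frac1N\sum_{i\in\G}\delta_{(y_i(t),u_i(t))},\qquad\nu=\mu-f.$$
Convolutions with $K_r$ act on the spatial marginals. For $X\in\R^2$, let $\gamma_r(X)=(\pi r^2)^{-1}e^{-|X|^2/r^2}$. These Gaussians satisfy
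\begin{equation}\label{gauss}
\gamma_r*\gamma_s=\gamma_{\sqrt{r^2+s^2}},\qquad\Big(1+\frac{|X|}r\Big)\gamma_r+r|\nabla\gamma_r|\le C\gamma_{2r}.
\end{equation}
The content of the flux tube with center $Y\in\R^2$ and radius $r$ is the measure $\nu^{Y,r}$ on $\R$ defined by
$$\int\varphi\,d\nu^{Y,r}=\int\gamma_r(x_\perp-Y)\,\varphi(z)\,d\nu.$$
We define $\mu^{Y,r}$ and $f^{Y,r}$ in the same way, and we measure the error at resolution $r$ by
$$D_r(t)=\int_{\R^2}\|\nu^{Y,r}(t)\|\,dY.$$
We have $D_r\le2$, and by (\ref{gauss}) $D_r$ is nonincreasing in $r$. For the initial error, we denote by $d_h$ the supremum of $\int\varphi\,d(\mu_N(0)-f_0)$ over the functions such that $|\varphi|\le1$, $|\nabla_{z,u}\varphi|\le1$ and $|\nabla_\perp\varphi|\le1/h$.

We shall prove the following estimate, which will be used again in Section 4.

\begin{prop}\label{stab}
Let $h_0=N^{-\alpha_0}$ and $h_1=N^{-\alpha_1}$, with fixed $\alpha_0>\alpha_1>0$. Assume that
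\begin{equation}\label{tube}
\sup_{Y}\frac1N\sum_{i=1}^N\gamma_{h_0}(X_i-Y)\le C.
\end{equation}
Then for all $t\le T$,
$$D_{h_1}(t)+\|\mu_N(t)-f(t)\|\le N^{o(1)}\delta_N,\qquad\delta_N=d_{h_0}+N^{-\eta/3}+N^{4\eta}\Big(h_1^{1/4}+\frac{h_0}{h_1}\Big).$$
\end{prop}

\subsection*{\underline{Step 1}: A one-dimensional estimate in each tube}

For a Schwartz function $k$ on $\R$, we write $k_r(z)=k(z/r)$.

\begin{lem}\label{oned}
Let $\mu_1,\mu_2,\rho_1,\rho_2$ be nonnegative measures on $\R$ of mass at most $A$. Assume that $\rho_1$ and $\rho_2$ have densities bounded by $A$. Then, with $C$ depending only on $k$,
$$\int|k_r*(\mu_1-\rho_1)|\,d\mu_2\le CA\,\delta,\qquad\delta=\|\mu_1-\rho_1\|+\|\mu_2-\rho_2\|.$$
\end{lem}

\begin{proof}
For $l=1,2$, the masses of $\mu_l$ and $\rho_l$ differ by at most $\delta$. We multiply the heavier measure by a constant to make them equal, which changes the left hand side by at most $CA\delta$. By Kantorovich duality, there is then a coupling $\pi_l(dz_l,d\bar z_l)$ of $\mu_l$ and $\rho_l$ such that $\int\theta_l\,d\pi_l\le2\delta$, where $\theta_l=\min(1,|z_l-\bar z_l|)$. We have
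$$|k_r(z_2-z_1)-k_r(\bar z_2-\bar z_1)|\le\sum_{l=1,2}\Big(2\|k\|_\infty\theta_l+\int_{|y-\bar z_2+\bar z_1|\le2\theta_l}|k_r'(y)|\,dy\Big).$$
We integrate against $\pi_1\otimes\pi_2$. In the term $l=1$ we integrate first against $\pi_2$, whose $\bar z_2$-marginal has density at most $A$. Since $\|k_r'\|_{L^1}=\|k'\|_{L^1}$, this gives at most $CA\theta_1$. The term $l=2$ is symmetric. Hence
$$\int|k_r*\mu_1(z_2)-k_r*\rho_1(\bar z_2)|\,d\pi_2\le CA\delta.$$
Finally $k_r*\rho_1$ and its derivative are bounded by $CA$, so that $\bar z_2$ can be replaced by $z_2$ with an error $CA\delta$.
\end{proof}

From now on $k^0(z)=(2\pi)^{-1/2}e^{-z^2/2}$ and $k(z)=zk^0(z)$. The kernel $K_r$ factorizes:
\begin{equation}\label{fact}
K_{r,\parallel}(x)=(\gamma_r*\gamma_r)(x_\perp)\,k_r(z),\qquad K_{r,\perp}(x)=-(r\nabla\gamma_r*\gamma_r)(x_\perp)\,k^0_r(z).
\end{equation}
Let $r\ge h_0$. By (\ref{gauss}) and (\ref{tube}), the masses of $\mu^{Y,r}$ and $f^{Y,r}$ and the density of $f^{Y,r}$ are at most $C\min(1,r^{-2})$. Since $D_{2r}\le D_r$, Lemma \ref{oned} yields
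\begin{equation}\label{J}
J_r:=\int_{\R^2}\int_\R|k_r*\nu^{Y,r}|\,d\mu^{Y,2r}\,dY\le C\min(1,r^{-2})\,D_r\qquad(r\ge h_0).
\end{equation}
The same bound holds with $k^0$ in place of $k$. By (\ref{gauss}) and (\ref{fact}), it also holds for $\int|K_r*\nu|\,d\mu$, and therefore
\begin{equation}\label{far}
\int_h^\infty\int|K_r*\nu|\,d\mu\,\frac{dr}r\le C\log N\;D_h\qquad(h\ge h_0).
\end{equation}

For smaller radii a crude bound is enough. The discs of radius $\frac12N^{-1/2-\eta}$ centered at the points $X_j$, $j\in\G$, are disjoint. For $X$ in the $j$-th disc and $i\in\G\setminus\{j\}$, we have $\gamma_r(X_{ij})\le4\gamma_{2r}(X_i-X)$. Integrating in $X$, we get
\begin{equation}\label{row}
\frac1N\sum_{j\in\G\setminus\{i\}}\gamma_r(X_{ij})\le CN^{2\eta}\qquad(i\in\G,\ r>0).
\end{equation}
Since $k(0)=0$ and $|k_r*f^{Y,r}|\le Cr$, it follows that
\begin{equation}\label{Jcrude}
J_r\le\frac C{N^2}\sum_{i,j\in\G,\ i\ne j}\gamma_{\sqrt5r}(X_{ij})+Cr\le CN^{2\eta}\qquad(r\le1).
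\end{equation}

\subsection*{\underline{Step 2}: The effect of close encounters}

The next lemma expresses that two particles cannot remain close to each other while having different velocities.

\begin{lem}\label{block}
If $|\dot\zeta|+|\ddot\zeta|\le V$ on $[0,T]$, then $\int_0^T|k_r(\zeta)|\,|\dot\zeta|\,dt\le C\sqrt{rV}$.
\end{lem}

\begin{proof}
The function $\chi(y)=\int_0^yk^2$ is bounded. An integration by parts gives
$$\int_0^Tk_r(\zeta)^2\,\dot\zeta^2\,dt=r\int_0^T\dot\zeta\,\frac d{dt}\chi(\zeta/r)\,dt\le CrV,$$
and we conclude with the Cauchy-Schwarz inequality.
\end{proof}

By (A1) and (\ref{redeq}), this applies to $\zeta=z_{ij}$ for $i,j\in\G$, with $V=CN^{3\eta}$. As $|zk_r(z)|\le Cr$, we obtain
\begin{equation}\label{pair}
\int_0^T|k_r(z_{ij})|\,(|z_{ij}|+|u_{ij}|)\,dt\le CN^{3\eta/2}\sqrt r\qquad(r\le1).
\end{equation}

\subsection*{\underline{Step 3}: Transport of the test functions}

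Fix $t\le T$ and $h\in[h_0,h_1]$, and set $\ell=h_1^{1/4}$. We consider test functions
\begin{equation}\label{test}
\Phi(x,u)=\int\gamma_h(x_\perp-Y)\,\varphi(Y,z,u)\,dY,
\end{equation}
where $\varphi$ is measurable, bounded by $1$ and $1$-Lipschitz in $(z,u)$. The supremum of $\int\Phi\,d\nu(t)$ over the $\varphi$ which do not depend on $u$ is $D_h(t)$. (By continuity of $Y\mapsto\nu^{Y,h}$, it suffices to take $\varphi$ piecewise constant in $Y$.) We mollify $\varphi$ in $(z,u)$ at scale $\ell$. This changes $\int\Phi\,d\nu(t)$ by at most $C\ell$, and we then have
$$|\nabla_{z,u}\Phi|\le1,\qquad|\nabla_\perp\Phi|+|\nabla_\perp\nabla_{z,u}\Phi|\le C/h,\qquad|\nabla^2_{z,u}\Phi|\le C/\ell.$$

Let $(Z,U)$ be the value at time $t$ of the solution of $\dot Z=U$, $\dot U=E^\ell_\parallel(\cdot,x_\perp,Z)$ which equals $(z,u)$ at time $s\le t$. By (\ref{El}), $|\nabla E^\ell|\le\omega^2$ with $\omega=C\sqrt{\log N}$. As in \cite{LP}, we use that the equation is of second order:
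$$|\partial_uZ|\le\omega^{-1}e^{\omega(t-s)},\qquad|\partial_uU|\le e^{\omega(t-s)}.$$
Since $e^{C\omega}=N^{o(1)}$, the variational equations also show that all first derivatives of $(Z,U)$ with respect to $(x,u)$ are bounded by $N^{o(1)}$, and all second derivatives by $N^{o(1)}/\ell$.

Set $\Phi_s(x,u)=\Phi(x_\perp,Z,U)$ and $\psi=\partial_u\Phi_s$. Define
$$p=p(t-s)=\begin{cases}\omega^{-1}e^{\omega(t-s)}&\text{if $\varphi$ does not depend on $u$},\\ 2e^{\omega(t-s)}&\text{otherwise.}\end{cases}$$
The chain rule gives
\begin{equation}\label{psi}
|\psi|\le p,\qquad|\nabla_{z,u}\psi|\le\frac{N^{o(1)}}\ell,\qquad|\nabla_\perp\psi|\le\frac{Cp}h+\frac{N^{o(1)}}\ell\le\frac{C'p}h,
\end{equation}
where we have used $p\ge1/\omega$ and $h\le\ell^4$. It also gives $|\int\Phi_0\,d\nu(0)|\le N^{o(1)}d_{h_0}+CN^{-\eta}$.

The function $\Phi_s$ solves $(\partial_s+u\partial_z+E^\ell_\parallel\partial_u)\Phi_s=0$. Consequently
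$$\frac d{ds}\int\Phi_s\,d\nu(s)=\frac1N\sum_{i\in\G}\psi(y_i,u_i)\big(F_{i,\parallel}-E^\ell_\parallel(y_i)\big)-\int\psi\,(E_\parallel-E^\ell_\parallel)f\,dx\,du.$$
We use (\ref{dec}), (\ref{El}) and (\ref{redeq}), and recall that $K_r(0)=0$. This yields
\begin{equation}\label{duh}
\Big|\int\Phi\,d\nu(t)\Big|\le N^{o(1)}\delta_N+\int_0^t\int_0^\infty|I_r(s)|\,\frac{dr}r\,ds,\qquad I_r=\int\psi\;(K_{r,\parallel}*\nu)\,d\mu.
\end{equation}

\subsection*{\underline{Step 4}: Estimate on the nonlinear term}

For $r\ge h$, (\ref{far}) gives
\begin{equation}\label{e1}
\int_h^\infty|I_r|\,\frac{dr}r\le Cp\log N\;D_h.
\end{equation}
For $r\le h$, we use (\ref{fact}) to write
$$I_r=\iint\gamma_r(x_\perp-Y)\,\psi(x_\perp,z,u)\,(k_r*\nu^{Y,r})(z)\,d\mu\,dY=I_r'+I_r'',$$
where $I_r''$ is the same integral with $\psi(Y,z,u)$ in place of $\psi(x_\perp,z,u)$.

\begin{itemize}
\item \emph{Estimate on $I_r'$.} By (\ref{gauss}) and (\ref{psi}), $|I_r'|\le Cp\,\frac rh\,J_r$. With (\ref{J}) and (\ref{Jcrude}), we get
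\begin{equation}\label{e2}
\int_0^h|I_r'|\,\frac{dr}r\le Cp\left(N^{2\eta}\frac{h_0}h+\int_{h_0}^h\frac rh\,D_r\,\frac{dr}r\right).
\end{equation}

\item \emph{Estimate on $I_r''$.} We split $\nu^{Y,r}=\mu^{Y,r}-f^{Y,r}$. The contribution of $f^{Y,r}$ is at most $Cpr$. Since $k$ is odd, that of $\mu^{Y,r}$ equals
$$\frac1{2N^2}\sum_{i,j\in\G,\ i\ne j}k_r(z_{ij})\int\gamma_r(X_i-Y)\gamma_r(X_j-Y)\big[\psi(Y,z_i,u_i)-\psi(Y,z_j,u_j)\big]dY.$$
By (\ref{psi}), its modulus is at most
$$\frac{N^{o(1)}}{\ell}\,\frac1{N^2}\sum_{i,j\in\G,\ i\ne j}\gamma_{\sqrt2r}(X_{ij})\,|k_r(z_{ij})|\,(|z_{ij}|+|u_{ij}|).$$
The points $X_i$ do not depend on time, so that (\ref{row}) and (\ref{pair}) give
\begin{equation}\label{e3}
\int_0^t\int_0^h|I_r''|\,\frac{dr}r\,ds\le N^{4\eta}\frac{\sqrt h}\ell\le N^{4\eta}h_1^{1/4}.
\end{equation}
\end{itemize}

\subsection*{\underline{Step 5}: Closing the estimate over all radii}

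The bound (\ref{e2}) involves finer resolutions than $h$, but with the small factor $r/h$. We therefore introduce
$$M(t)=\sup_{h_0\le h\le h_1}\frac h{h_1}\,D_h(t).$$
We insert (\ref{e1})--(\ref{e3}) in (\ref{duh}) and multiply by $h/h_1\le1$. For all test functions (\ref{test}), we obtain
\begin{equation}\label{close}
\frac h{h_1}\Big|\int\Phi\,d\nu(t)\Big|\le N^{o(1)}\delta_N+C\log N\int_0^tp(t-s)M(s)\,ds.
\end{equation}
Take the supremum over $h$ and over the $\varphi$ which do not depend on $u$:
$$M(t)\le N^{o(1)}\delta_N+C\omega\int_0^te^{\omega(t-s)}M(s)\,ds.$$
Gronwall's lemma, applied to $e^{-\omega t}M(t)$, gives $M(t)\le N^{o(1)}\delta_N\,e^{(C+1)\omega T}=N^{o(1)}\delta_N$. This bounds $D_{h_1}$.

Now let $\varphi(x,u)$ be $1$-Lipschitz and bounded by $1$. The function (\ref{test}) with $h=h_1$ differs from $\varphi$ by at most $h_1$, so that (\ref{close}) gives $\|\nu(t)\|\le N^{o(1)}\delta_N$. Moreover $\|\mu_N-\mu\|\le CN^{-\eta}$ by Propositions \ref{conf} and \ref{red}. Proposition \ref{stab} is proved.

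To deduce Theorem \ref{main}, we choose
$$h_0=N^{-\beta/3},\qquad h_1=h_0^{4/5},\qquad\eta=\min(a,\beta)/70.$$
The function $\gamma_{h_0}$ and its gradient are bounded by $Ch_0^{-3}$, and the $x_\perp$-marginal of $f_0$ is bounded. Hence (A3) implies (\ref{tube}). It also implies $d_{h_0}\le2N^{-2\beta/3}$. Finally $h_1^{1/4}=h_0/h_1=N^{-\beta/15}\le N^{-14\eta/3}$. Thus $\delta_N\le CN^{-\eta/3}$, and the theorem follows. \qed

\section{Proof of Theorem \ref{random}}

We use McDiarmid's inequality (\cite{Mc}): if a function $S$ of $N$ independent variables changes by at most $c$ when one variable is modified, then $\PP(S\ge\EE S+s)\le\exp(-2s^2/Nc^2)$.

\subsection*{\underline{Step 1}: Independent data are admissible}

The probability that $|x_n(0)-x_j(0)|<1/n$ for some $j<n$ is at most $Cn^{-2}$, and the positions are almost surely distinct. The Borel-Cantelli lemma gives (A1).

Let $\eta\in(0,1/4]$ and $g=N^{-1/2-\eta}$. The probability that some disc of radius $g$ contains $m+1$ of the points $X_i$ is at most $N^{m+1}(Cg^2)^m=C^mN^{1-2\eta m}$. This is summable if $m>1/\eta$. The number of points having a neighbour within distance $g$ has expectation at most $CN^{1-2\eta}$. It changes by a bounded amount when one point is moved, because the points whose only neighbour is a given point are $g$-separated and lie in a disc of radius $g$. It therefore exceeds $N^{1-3\eta/2}$ with probability at most $\exp(-N^{1/4}/C)$. Applying the Borel-Cantelli lemma for rational $\eta$, we obtain (A2) for all $\eta$ by monotonicity.

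Let $N^{-1/2}\le h\le1$ and $\theta=(Nh^2)^{-1/6}$. Cover the support of $f_0$ by $C\theta^{-4}h^{-2}$ boxes with sides $\theta h$ in $x_\perp$ and $\theta$ in $(z,u)$. The test functions defining $d_h$ oscillate by at most $C\theta$ on each box. By the Cauchy-Schwarz inequality,
$$\EE\,d_h\le C\theta+C(\theta^{-4}h^{-2}/N)^{1/2}\le C(Nh^2)^{-1/6}.$$
Moving one point changes $d_h$ by at most $2/N$. Hence, if $h=N^{-\alpha}$ with $0\le\alpha<1/2$ fixed, we have almost surely, for $N$ large,
\begin{equation}\label{dh}
d_h\le(Nh^2)^{-1/7}.
\end{equation}
The case $h=1$ gives (A3).

\subsection*{\underline{Step 2}: Convergence of the force above the scale $N^{-1/2}$}

Fix $\kappa\in(0,1/20)$ and set
$$h_0=N^{-1/2+\kappa/2},\quad h_1=N^{-1/2+\kappa},\quad\lambda=N^{-1/2+2\kappa},\quad\eta=\min(a/32,\kappa/10).$$
By Chernoff's bound, almost surely and for $N$ large, each square of a grid of mesh $h_0$ contains at most $CNh_0^2$ of the points $X_i$. This gives (\ref{tube}). By (\ref{dh}), $\delta_N$ is bounded by a negative power of $N$. Proposition \ref{stab} then shows that $\log N\,\sup_{t\le T}D_{h_1}(t)\to0$ almost surely.

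For $i\in\G$ we have
\begin{equation}\label{split}
F_i-E(y_i)=\mathcal E_i+\int_{h_1}^\infty K_r*\nu(y_i)\frac{dr}r+\int_0^{h_1}K_r*\mu(y_i)\frac{dr}r+O(h_1).
\end{equation}
By (\ref{redeq}) and (\ref{far}), the moduli of the first two terms tend to zero on average over $i$, uniformly in time. For the third one we use
$$\int_0^{h_1}|K_r(x)|\frac{dr}r\le C|x|^{-2}e^{-|x|^2/4h_1^2}.$$
The particles with $|y_i-y_j|>\lambda$ thus contribute $o(1)$. The others satisfy $|x_i-x_j|\le2\lambda$ by Proposition \ref{conf}.

Let $\chi_i(t)=1$ if $|x_i(t)-x_j(t)|\le2\lambda$ for some $j\ne i$, and $\chi_i(t)=0$ otherwise. The third term of (\ref{split}) is bounded by $CS_i\chi_i(t)+o(1)$, where $C$ is an absolute constant and
$$S_i=\frac1N\sum_{j\ne i,\ |X_{ij}|\le\lambda}|X_{ij}|^{-2}.$$
The proportion of indices outside $\G$ tends to zero. By exchangeability and dominated convergence,
\begin{equation}\label{reduce}
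\EE\min\Big(1,\int_0^T|F_1-E(t,y_1)|\,dt\Big)\le o(1)+\EE\min\Big(1,CS_1\int_0^T\chi_1\,dt\Big).
\end{equation}

\subsection*{\underline{Step 3}: The nearest neighbours}

In this step the constants $C$ do not depend on $\kappa$. Let $b=(N\log N)^{-1/2}$. With probability at least $1-C/\log N$, we have $|X_{1j}|\ge b$ for all $j\ne1$. Conditionally on $X_1$, the part of $S_1$ with $|X_{1j}|\ge b$ has expectation at most $C\log(\lambda/b)$ and variance at most $C/(Nb^2)=C\log N$. By Chebyshev's inequality,
\begin{equation}\label{S}
\PP(S_1\le C\kappa\log N)\to1.
\end{equation}

We gain back this logarithm from Liouville's theorem. Let $\Omega$ be the event that $N^{-2}\sum_{i\ne j}|x_i(0)-x_j(0)|^{-1}\le C$. For $C$ large, $\PP(\Omega)\to1$ by Chebyshev's inequality, since $|x|^{-1}$ is locally square integrable. On $\Omega$, the conservation of energy gives $\sum_i(|x_i(t)|^2+|v_i(t)|^2)\le CN$ for $t\le T$. The flow of (\ref{newton}) preserves the Lebesgue measure, so that the law of the configuration at time $t$ has density at most $\|G_0\|_\infty^N$. Denoting by $\mathbb Q$ the standard Gaussian measure on $\R^{6N}$, we deduce that for every Borel set $\mathcal A$,
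$$\PP\big(\Omega\cap\{(x_i(t),v_i(t))_{i\le N}\in\mathcal A\}\big)\le e^{CN}\,\mathbb Q(\mathcal A).$$

If $\sum_i\chi_i\ge2n$, then $n$ particles are within $2\lambda$ of a particle of smaller index, or $n$ particles are within $2\lambda$ of a particle of larger index. We choose these $n$ indices and condition successively. Since $\lambda\le N^{-2/5}$, the $\mathbb Q$-measure of this set is at most
$$2\cdot2^N(CN\lambda^3)^n\le e^{CN}N^{-n/5}.$$
Taking $n=\lceil C'N/\log N\rceil$ with $C'$ large, we get $\PP(\Omega\cap\{\sum_i\chi_i(t)\ge2n\})\le e^{-N}$. By exchangeability,
\begin{equation}\label{chi}
\EE\,[\mathbf 1_\Omega\,\chi_1(t)]\le C/\log N\qquad(t\le T).
\end{equation}
By (\ref{S}) and (\ref{chi}), the upper limit of the right hand side of (\ref{reduce}) is at most $C\kappa$. As $\kappa$ is arbitrary,
\begin{equation}\label{force2}
\int_0^T|F_1-E(t,y_1)|\,dt\to0\quad\text{in probability}.
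\end{equation}

\subsection*{\underline{Step 4}: The trajectories}

By (\ref{force2}), $(z_1,u_1)$ solves the equation of $(\bar z,\bar u)$ up to an error which tends to zero in $L^1(0,T)$. Since $E$ is log-Lipschitz, Osgood's lemma gives (\ref{par}), and (\ref{force}) follows. Together with (\ref{xi}), this gives (\ref{drift}). Finally,
$$R(-t/\epsilon)v_{1,\perp}(t)-v_{1,\perp}(0)=\int_0^tR(-s/\epsilon)F_{1,\perp}(s)\,ds.$$
By (\ref{force}) we may replace $F_1(s)$ by $E(s,\bar x(s))$, which is bounded and does not depend on $N$. The Riemann-Lebesgue lemma then gives (\ref{gyr}). \qed

\section{Proof of Theorem \ref{sharp}}

Along a subsequence, we have
$$\tau:=\frac{\min(\epsilon,N^{-1/2})}{\log N}=N^{-1/2-o(1)}.$$
We construct the configurations for these $N$, and use any admissible sequence for the others. The particles will collide in pairs at time $\tau$, before the magnetic field has had time to act.

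Let $e_x$ be a unit vector orthogonal to $e_z$. By Rutherford's formula, the equation $\ddot q=2K(q)$ has a solution with $\dot q(-\infty)=2e_x$ and $\dot q(+\infty)=2e_z$. It satisfies $|q(s)|\ge c(1+|s|)$ for some $c>0$, and $\dot q$ reaches its limits at the rate $1/|s|$.

Choose $\lceil N/2\rceil$ distinct sites $Y_l$ in a square grid of $[0,1)^2$ with $\lceil\sqrt{N/2}\,\rceil^2$ points. The mesh is at least $N^{-1/2}$. Choose $(\hat z_l,w_l)\in[0,1]^2$ so that the empirical measure of the points $(Y_l,\hat z_l,w_l)$ is within $CN^{-1/6}$ of $f_0$. For this it suffices to cut both unit squares into cells of side $1/\lfloor N^{1/6}\rfloor$, and to spread the sites of each cell of the first square evenly over the cells of the second.

We prescribe the configuration \emph{at time $\tau$}. At site $l$ we put two particles, with positions and velocities
$$(Y_l,\hat z_l)\pm\frac{q(0)}{2N},\qquad w_le_z\pm\frac{\dot q(0)}2.$$
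If $N$ is odd, we omit one particle; its partner is negligible in $\mu_N$. We solve (\ref{newton}) on $[0,2\tau]$.

As long as each particle stays within $N^{-1/2}/4$ of its site in the perpendicular plane, the force due to the other sites is at most $C\log N$. The energy of each pair, and hence each velocity, then remains bounded. The displacements are $O(\tau)=o(N^{-1/2})$, so that these bounds hold on all of $[0,2\tau]$. In particular the parallel velocity of the center of mass of pair $l$ is $w_l+O(\tau\log N)$.

Let $q_N(s)/N$ be the relative position of a pair at time $\tau+s/N$, for $|s|\le N\tau$. Then
$$\ddot q_N=2K(q_N)+P_N,\qquad|P_N|\le\sigma:=\frac{C(\epsilon^{-1}+\log N)}N,\qquad|P_{N,\parallel}|\le\frac{C\log N}N.$$
We have $\sigma N\tau\to0$, and so $\sigma\le(N\tau)^{-1}\le N^{-1/3}$. The difference $\zeta=q_N-q$ vanishes at $s=0$ together with its derivative. As long as $|\zeta|\le c(1+|s|)/2$,
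$$|\ddot\zeta|\le C(1+|s|)^{-3}|\zeta|+\sigma.$$
Gronwall's lemma for the supremum of $|\dot\zeta|$ between $0$ and $s$ gives $|\dot\zeta|\le C\sigma|s|$ and $|\zeta|\le C\sigma s^2$. Since $\sigma N\tau\to0$, these estimates hold for all $|s|\le N\tau$. Going back to the parallel component of the equation, we get $|\dot\zeta_\parallel|\le C(\sigma+\tau)\log N$.

At time $0$, the two members of a pair thus have relative position $-2\tau e_x+o(\tau)$ and parallel velocities $w_l+O(N^{-1/4})$. All the distances $|X_{ij}|$ are at least $\tau=N^{-1/2-o(1)}$. Hence (A1), (A2) and (A3) hold, with $\beta=1/7$.

At time $2\tau$, the parallel velocities are $w_l\pm1+o(1)$. The measure $\mu_N(2\tau)$ therefore gives mass at most $1/N$ to the set $\{1/4\le u\le3/4\}$, while $f(2\tau)$ converges weakly to $f_0$. Testing against a nonnegative Lipschitz function of $u$ supported in $[1/4,3/4]$ concludes the proof. \qed

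\section{Concluding comments}

\subsection{Comments on the results}

In physical terms, $N$ is the number of particles in a Debye sphere, and $\epsilon$ is the ratio of the Larmor radius to the Debye length $\lambda_D$. The threshold reads $r_L\ll\sqrt{\lambda_Db_0}$, where $b_0\sim\lambda_D/N$ is the distance of closest approach. This is a regime of cold non-neutral plasmas in Penning traps. It is not the regime of the ions in a tokamak.

The rate in Theorem \ref{main} is certainly far from optimal, but its exponent does not deteriorate with $T$. Theorem \ref{sharp} relies on specially prepared configurations, and says nothing against the validity of the limit for independent data in weaker fields.

\subsection{A screened model}

In \cite{HK}, the ions interact through a linearized Boltzmann law for the electrons, that is through a screened potential. Theorems \ref{main} and \ref{random} also hold for the potential $e^{-|x|}/4\pi|x|$. Indeed this amounts to inserting the factor $e^{-r^2/2}\le1$ in (\ref{dec}), and the remaining arguments only use that the potential is radial, nonnegative and bounded by $C/|x|$, with $|\nabla^jK|\le C|x|^{-2-j}$ for $j=0,1$.

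\subsection{Prospects}

The symmetrization of Section 3 uses that the particles are identical. Several species, or a non-uniform field in which the magnetic moment affects the parallel motion, would require another argument. We have also not derived the finite Larmor radius models of \cite{FS2} and \cite{HK} from point charges. In that scaling each Larmor disc meets a positive fraction of the others, and the problem seems to be as hard as the mean-field limit without magnetic field.

\end{document}
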